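# The lamellar phase of the Ohta–Kawasaki functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground states of the Ohta–Kawasaki functional are exactly one-dimensional and periodic when the interfaces are sufficiently thin and the volume fraction is sufficiently close to one half. This holds in every dimension, for diffuse and for sharp interfaces, with thresholds independent of the size of the system.

## 1. Introduction

Let $\mathbb T=\mathbb R^d/\mathcal L$ be a flat torus. For $u$ with mean $m$, let $-\Delta\phi=u-m$. The Ohta–Kawasaki energy [OK] and its sharp-interface limit are
$$E_\varepsilon(u)=\int_{\mathbb T}\frac\varepsilon2|\nabla u|^2+\frac{(1-u^2)^2}{2\varepsilon}+|\nabla\phi|^2,\qquad E_0(u)=\frac23|Du|(\mathbb T)+\int_{\mathbb T}|\nabla\phi|^2 .$$
They are defined on $H^1\cap L^4$ and on $BV(\mathbb T;\{\pm1\})$, respectively. Other positive coefficients reduce to these by scaling.

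For $d=1$, the function $-\phi'$ has the two preferred slopes $1-m$ and $-(1+m)$. These energies are then the case $s=0$ of the models in the last section of De Luca–Ponsiglione–Spadaro [DPS], whose subject is periodicity for unequal slopes. The basic question behind such one-dimensional results is whether an isotropic energy selects a periodic pattern in higher dimensions; see [Ch].

**Previous results.**

- In one dimension, periodicity for small $\varepsilon$ is due to Müller [Mü] for $m=0$, and to Ren–Wei [RW] and Chen–Oshita [CO] in general.
- For $d\ge2$, minimizers have uniformly distributed energy [ACO, Sp]. Minimizers of $E_0$ are lamellar on small two-dimensional tori [ST] and in thin domains [MS].
- Stripes are known to be optimal for rapidly decaying interactions near a critical coupling [GS, DR]. This includes an anisotropic diffuse model [DKR].
- The strongest result for the present energies is due to Reggiani [Re]. By a Fourier certificate, he proves that lamellae minimize $E_0$ and its screened version when $m=0$ and $2\le d\le7$.

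For the Ohta–Kawasaki energy we go beyond all three restrictions $\varepsilon=0$, $m=0$ and $d\le7$.

**Theorem 1.** *For every $d\ge2$ there are $\varepsilon_0,m_0,C>0$ with the following property. For $0\le\varepsilon\le\varepsilon_0$ and $|m|\le m_0$ there is a nonconstant periodic function $U:\mathbb R\to\mathbb R$, with mean $m$ and energy per unit length $e=e(\varepsilon,m)$, such that on every flat torus $\mathbb T$, every $u$ of mean $m$ satisfies*
$$E_\varepsilon(u)\ge e|\mathbb T|.$$
*Equality holds if and only if $u(x)=U(x\cdot n+t)$ for a unit vector $n$ and some $t\in\mathbb R$.*

*Moreover, if $|u|\le2$ and $\hat b=\nabla\phi/\max(1,|\nabla\phi|)$, then for all $z\in\mathbb R^d$*
$$\int_{\mathbb T}|\hat b(x)\wedge\hat b(x+z)|^2dx\le C(1+|z|^2)\big(E_\varepsilon(u)-e|\mathbb T|\big).\tag{1}$$

*For $\varepsilon=0$ one has $e=(1-m^2)^{2/3}$, and $U=\pm1$ on alternating intervals of lengths $2(1-m^2)^{1/3}/(1\mp m)$.*

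So on every torus that accommodates the optimal period, however large, the minimizers are exactly the lamellae. On an arbitrary cubic torus of large side $L$, dilating $U$ gives $e\le L^{-d}\min E_\varepsilon\le e+CL^{-2}$. By (1), minimizers there have orientational order on all scales $o(L)$.

To my knowledge, this is the first proof of lamellar ground states in the bulk, in any dimension $d\geq2$, for the original diffuse functional or for any $m\ne0$. The thresholds $\varepsilon_0,m_0$ are not explicit. The fractional energies $0<s<1$ of [DPS] are not treated.

**Method.** We calibrate the energy by a vector field $\Lambda(|\nabla\phi|,u)\,\nu$, where $\nu=\nabla\phi/|\nabla\phi|$. Here $\Lambda$ is a Hamilton–Jacobi subsolution for the one-dimensional problem, as in weak KAM theory. We construct it exactly, as a cubic polynomial in $u$ (§§3–4).

The calibration leaves an error that is linear in $\operatorname{div}\nu$. A Bochner-type identity turns the main part of this error into a positive bending energy (§5). The rest is a spontaneous-curvature term caused by $m\neq0$. We show that its integral is quadratically small (§§6–8). For this we use a De Giorgi-type blow-up and the saddle-splay null Lagrangian of liquid crystal theory.

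**Conventions.** Except in §2.1 and at the end of §8, $\varepsilon>0$. The parameters $\varepsilon$ and $|m|$ are always sufficiently small. Limits and $o(1)$ refer to $(\varepsilon,m)\to(0,0)$ unless stated otherwise. Constants $c,C>0$ do not depend on $\varepsilon,m,u$ or $\mathbb T$. Functions on $\mathbb T$ are lifted to $\mathbb R^d$. We write
$$v=u-m,\qquad w=1-u^2,\qquad \hat p=\min(p,1).$$

## 2. Preliminaries

### 2.1. Sharp interfaces in one dimension

Let $u=\pm1$ have mean $m$ and $k$ jumps on a circle of length $L$. Then $\phi'$ has $k/2$ rising and $k/2$ falling affine pieces. The heights in each family sum to $L(1-m^2)/2$. A piece of height $H_i$ and slope $\sigma$ contributes at least $H_i^3/(12|\sigma|)$ to $\int\phi'^2$. With $H=L(1-m^2)/k$, convexity gives
$$\frac{E_0(u)}L\ge\frac{4(1-m^2)}{3H}+\frac{H^2}{12}\ge(1-m^2)^{2/3}.\tag{2}$$
Equality holds exactly for the pattern in Theorem 1.

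We also use the Modica–Mortola theorem [Mo]. As $\varepsilon\to0$, sequences of bounded energy are precompact in $L^2$. The first two terms of $E_\varepsilon$, which we call the interfacial energy, $\Gamma$-converge to $\frac23|Du|$ under the mass constraint. The third term is continuous in $L^2$.

### 2.2. A uniform bound

Minimizers of $E_\varepsilon$ exist by the direct method. After adding a constant to $\phi$, they solve
$$\varepsilon^2\Delta u=2u^3-2u+2\varepsilon\phi,\qquad-\Delta\phi=u-m.\tag{3}$$
Testing with truncated powers of $u$ shows that $u\in L^k$ implies $u\in L^{3k}$. Hence minimizers are smooth.

**Lemma 2.** *Smooth periodic solutions of (3) satisfy $|u|<2$.*

*Proof.* Let $\psi=2\varepsilon\phi$ and suppose $M=\max|u|\ge2$. Changing the signs of $u,\phi,m$ if necessary, assume $\min u=-M$. At a minimum point of $u$ we have $\psi\ge2M^3-2M$. At a maximum point of $\psi$ we have $u\ge m$. So $\max(\psi+u)\ge2M^3-2M+m$.

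At a maximum point of $\psi+u$, (3) gives
$$\psi+u\le3u-2u^3+2\varepsilon^3v\le2M^3-3M+2\varepsilon^3(M+|m|).$$
Thus $M\le|m|+2\varepsilon^3(M+|m|)$, a contradiction. ∎

## 3. The one-dimensional profile

Define $e$ as the minimum of
$$\frac1\ell\int_0^\ell\frac\varepsilon2U'^2+\frac{(1-U^2)^2}{2\varepsilon}+P^2,\qquad P(x)=-\int_0^x(U-m),$$
over $\ell\in[1,3]$ and $U\in H^1(0,\ell)$ of mean $m$. Fix a minimizer. By even reflection, $U$ extends to a $2\ell$-periodic solution of (3), with potential $\Phi$ and $\Phi'=P$.

By §2.1, $e\to1$, $\ell\to2$, and the interfacial energy on $(0,\ell)$ tends to $4/3$. After a reflection, $U\to\operatorname{sgn}(x-1)$ in $L^2$.

Since $\ell$ is interior, stationarity under dilations gives
$$\int_0^\ell\frac\varepsilon2U'^2=\int_0^\ell P^2=\int_0^\ell(U-m)\Phi.\tag{4}$$
Equation (3) has the first integral
$$\frac\varepsilon2U'^2=\frac{(1-U^2)^2}{2\varepsilon}+2(U-m)\Phi+P^2-e,\tag{5}$$
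where the constant is identified by integrating and using (4). The oscillation of $\Phi$ is bounded, so integrating (5) over $(\ell-\frac12,\ell)$ gives $|\Phi|\le C$. Consequently $|\partial^jU|\le C_j\varepsilon^{-j}$.

By (3) and (5), a blow-up at scale $\varepsilon$ around points where $U$ stays away from $\pm1$ subconverges to a translate of $\pm\tanh$. Such a layer lies at distance $\gg\varepsilon$ from the endpoints, where $U'=0$. It carries interfacial energy $4/3$, so there is only one layer.

Hence $U-m$ has exactly one zero in $[0,\ell]$. Move that zero to the origin. The interval becomes $[-\ell_-,\ell_+]$ with $\ell_\pm\to1$, and
$$\sup_{|x|\le7/4}|U(x)-\tanh(x/\varepsilon)|\to0.\tag{6}$$
On $[-\ell_-,\ell_+]$, the function $P$ increases from $0$ to $p_*:=P(0)\to1$ and then decreases to $0$.

**The inner limit.** Put $G=\varepsilon U'-(1-U^2)$. By (3),
$$\varepsilon G'=2UG+2\varepsilon\Phi.\tag{7}$$
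Equivalently, $(\omega G)'=2\omega\Phi$ with $\omega(x)=\exp(-\frac2\varepsilon\int_0^xU)$. By (6),
$$\omega(x')/\omega(x)\le C\exp(-|x'-x|/\varepsilon)\quad\text{for }0\le x\le x'\le\tfrac74\text{ or }-\tfrac74\le x'\le x\le0.\tag{8}$$
So $\int_{-7/4}^{7/4}\omega\Phi$ is exponentially small. Since $\omega(\varepsilon y)\to\operatorname{sech}^2y$ and $(\Phi(\varepsilon y)-\Phi(0))/\varepsilon\to y$, dominated convergence gives $\Phi(0)=o(\varepsilon)$.

Write $t=\tanh y$ and $\lambda=\log(2\cosh y)$. Then $\int_y^\infty s\operatorname{sech}^2s\,ds=\lambda-yt$. Integrating (7) from $7/4$, we obtain at $x=\varepsilon y$
$$U\to t,\quad\frac\Phi\varepsilon\to y,\quad\frac{p_*-P}\varepsilon\to\log\cosh y,\quad\frac G{\varepsilon^2}\to\bar G:=-2(\lambda-yt)\cosh^2y.\tag{9}$$
By the differential equations, the convergence holds in $C^\infty_{\rm loc}$ in $y$.

**Uniform estimates.** Write $f\in\mathcal S^a$ if $|\partial^jf|\le C_j(\varepsilon+|x|)^{a-j}$ for all $j\ge0$. We claim that on $0\le\pm x\le\ell_\pm$,
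$$U\mp1\in\varepsilon\mathcal S^{-1},\qquad\Phi\in\mathcal S^1,\qquad G\in\varepsilon\mathcal S^1.\tag{10}$$

Take $x\geq0$. On $[2\varepsilon,7/4]$, the function $f_j=\partial^j(U-1)$ solves
$$\varepsilon^2f_j''-c_j(x)f_j=2\varepsilon\partial^j\Phi+Q_j .$$
Here $c_0=2U(U+1)$ and $c_j=6U^2-2$ for $j\ge1$, so $c_j\ge2$. The term $Q_j$ is a sum of bounded multiples of products of at least two derivatives of $U$, of total order $j$.

Use induction on $j$, on intervals $[2\varepsilon,x_j]$ with $7/4>x_0>x_1>\dots>3/2$. The maximum principle applies with the barrier
$$C_j\big(\varepsilon+\varepsilon^{-j}\exp(-x/\varepsilon)+\varepsilon^{-j}\exp((x-x_j)/\varepsilon)\big).$$
It gives $|f_j|\le C_j(\varepsilon+\varepsilon^{-j}\exp(-x/\varepsilon))$ on $[0,x_{j+1}]$. This proves the claim for $U$, and then for $\Phi$.

Next differentiate (7) $j$ times. By induction, $\varepsilon(\partial^jG)'-2U\partial^jG=O(\varepsilon(\varepsilon+x)^{1-j})$. Integrating backwards with (8), again on slightly shrinking intervals, proves the claim for $G$.

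**The variable $p$.** For $0\le p\le p_*$, let $x_-(p)\le0\le x_+(p)$ be the solutions of $P(x)=p$ in $[-\ell_-,\ell_+]$. A subscript $\pm$ denotes evaluation at $x_\pm(p)$. Put
$$\delta=\varepsilon+|p-p_*|,\qquad\tau=\frac{p-p_*}\varepsilon,\qquad D=U_+-U_-,\qquad q(p,u)=(u-U_+)(u-U_-).$$
For $p\ge p_*$ set $q=v^2$.

For functions of $p\in[0,p_*]$, the notation $f\in\mathcal S^a$ means $|\partial_p^jf|\le C_j\delta^{a-j}$. For polynomials in $u$ it is meant coefficientwise.

On $\tau\le-1$ we have $|P'|\ge c$, $D\ge c$ and $\delta\asymp\varepsilon+|x_\pm|$, so (10) transfers to the variable $p$ there. By reflection, $U_\pm$ extend evenly across $p=0$. Hence
$$U_\pm=\pm1+O(\varepsilon),\qquad|\partial_pU_\pm|\le C\varepsilon p\qquad(p\le\tfrac12).\tag{11}$$

## 4. An exact polynomial calibration

For a function $\Lambda(p,u)$ define
$$R=\frac{w^2-\Lambda_u^2}{2\varepsilon}+v\Lambda_p+p^2-e.$$

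**Proposition 3.** *There is a cubic polynomial $\Lambda(p,\cdot)$ whose coefficients are $C^1$ on $[0,\infty)$, are smooth on each side of $p_*$, and extend to smooth odd functions near $p=0$. For $|u|\le2$ it has the following properties.*

1. *Along the profile, $\Lambda_u(P,U)=\varepsilon U'$ and $\Lambda_p(P,U)=2\Phi$.*
2. *For $p\le p_*$, $R=\rho(p)q^2/(2\varepsilon)$ with $\rho\in\mathcal S^2$ and $\rho\ge c\delta^2$. Also $\Lambda_p\in\mathcal S^1$ and $q+w\in\varepsilon\mathcal S^{-1}$.*
3. *For $p\ge p_*$, $R=\rho(p_*)v^4/(2\varepsilon)+R_0(p)$ with $R_0(p_*)=0$ and $R_0'\asymp p(p-p_*)/\delta$.*
4. *For all $p$,*
$$|\Lambda_p|+|\Lambda_u|\le C,\quad p|\Lambda_{pp}|\le C\hat p^2,\quad|\Lambda-p\Lambda_p|\le C\hat p^3,\quad|\Lambda_{pu}|\le C(\sqrt{\varepsilon R}+\varepsilon).$$

In particular, $R\ge0$, $R_0\asymp p(p-p_*)^2/\delta$ and $p^2\le C(1+R)$.

*Proof.* **Step 1: Hermite interpolation.** Let
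$$\Sigma(x)=\int_0^x\big(GU'-2(U-m)\Phi\big)\in\mathcal S^2.$$
For $p<p_*$, let $\Gamma(p,\cdot)$ be the cubic with $\Gamma(p,U_\pm)=\Sigma_\pm$ and $\Gamma_u(p,U_\pm)=G_\pm$. Set
$$\Lambda=u-u^3/3+\Gamma+c_* ,$$
with a constant $c_*$ chosen below. Then $\Lambda_u(P,U)=\varepsilon U'$. Differentiating $\Gamma(P,U)=\Sigma$ gives $\Lambda_p(P,U)=2\Phi$.

The derivative of $\Lambda(P,U)$ is $\varepsilon U'^2-2(U-m)\Phi$, which has integral zero by (4). Choose $c_*$ so that $\Lambda(P,U)$ vanishes at both endpoints. Reflection about either endpoint preserves $U$ and reverses the signs of $P$, $U'$ and the prescribed value of $\Lambda$. So $\Lambda$ extends oddly across $p=0$.

Along the profile, $R=0$ by (5). Differentiating $\Lambda_u(P,U)=\varepsilon U'$ and using (3) gives
$$R_u=(2U^3-2U)/\varepsilon+2\Phi-\varepsilon U''=0.$$
So the quartic $R(p,\cdot)$ has double roots at $U_\pm$, and $R=\rho q^2/(2\varepsilon)$ for some $\rho(p)$. If $\gamma(p)$ is the coefficient of $u^2$ in $\Gamma_u$, comparing leading coefficients gives
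$$\rho=2\gamma-\gamma^2+\tfrac23\varepsilon\gamma'.\tag{12}$$

**Step 2: estimates.** Let $I$ be the affine function of $u$ with $I(U_\pm)=G_\pm$. Then
$$\Gamma_u=\gamma q+I,\qquad\Gamma=\frac12\sum_\pm\Big(\Sigma_\pm+\int_{U_\pm}^u\Gamma_u\Big).$$
The condition $\int_{U_-}^{U_+}\Gamma_u=\Sigma_+-\Sigma_-$ reads, after an integration by parts,
$$\frac{D^3}6\gamma=\frac D2(G_++G_-)-\int_{x_-}^{x_+}GU'\,dx+2\int_{x_-}^{x_+}(P-p)P\,dx.\tag{13}$$
On $\tau\le-1$, these formulas and (10) give
$$\gamma,\Gamma,\rho\in\mathcal S^2,\qquad I\in\varepsilon\mathcal S^1,\qquad q+w\in\varepsilon\mathcal S^{-1}.\tag{14}$$

For bounded $\tau$, parametrize the profile by $\zeta=\operatorname{sgn}(x)\sqrt{(p_*-P)/\varepsilon}$. By (9), this is a smooth coordinate that converges smoothly as a function of $y$.

The right side of (13), divided by $\varepsilon^2$, is smooth and odd in $\zeta$. It vanishes to third order at $0$: its first two terms form a trapezoid-rule error, and $P-p=O(\varepsilon\zeta^2)$ in the last. Also $D/\zeta$ is smooth, with a positive limit.

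Hence the coefficients of $q$, $I/\varepsilon^2$ and $\Gamma/\varepsilon^2$ are smooth even functions of $\zeta$ that converge smoothly. They therefore converge smoothly in $\tau=-\zeta^2$, up to $\tau=0$. So (14) holds on all of $[0,p_*]$. In particular $|\Lambda_{pu}|\le C(\delta|q|+\varepsilon)$, and by oddness $|\Lambda_{pp}|\le Cp$.

**Step 3: positivity of $\rho$.** Let $\sigma=p_*-p$. As $\varepsilon$, $m$ and $\varepsilon/\sigma$ tend to zero, (6) gives
$$D\to2,\qquad x_\pm=\pm\sigma(1+o(1)),\qquad P(x)=p_*-|x|+o(\sigma)\ \text{ on }[x_-,x_+].$$
The first two terms on the right of (13) are $O(\varepsilon\delta)$. Therefore
$$\gamma=\tfrac32\sigma^2-\tfrac12\sigma^3+o(\sigma^2).$$
By (12), $\rho\ge c\delta^2$ for $\tau\le-T$, where $T$ is a fixed large number.

On $[-T,0]$ we have $\rho/\varepsilon^2\to\bar\rho(\tau)$, and it suffices to show $\bar\rho>0$. Write $\tau=-\log\cosh y$ with $y\ge0$. By (9), $\Sigma/\varepsilon^2\to-2\int_0^y\lambda$. This limit is odd in $y$ and $\bar G$ is even. So $\Gamma/\varepsilon^2\to\bar\alpha(\tau)u+\bar\gamma(\tau)u^3/3$, where
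$$\bar\alpha+\bar\gamma t^2=\bar G,\qquad\bar\alpha t+\bar\gamma t^3/3=-2\int_0^y\lambda .$$
From $R(p_*,m)=0$ we get $(p_*^2-e)/\varepsilon\to\bar G(0)=-2\log2$. Passing to the limit in $R/\varepsilon$ gives
$$\tfrac12\bar\rho\,(u^2-t^2)^2=-(1-u^2)(\bar\alpha+\bar\gamma u^2)+\bar\alpha'u^2+\tfrac13\bar\gamma'u^4+2\tau-2\log2.\tag{15}$$
Set $u=0$ and substitute the value of $\bar\alpha$:
$$\tfrac12\bar\rho\,t^5=3\int_0^y\lambda-(\lambda-yt)\sinh y\cosh y-2t\lambda.$$
The $y$-derivative of the right side is $2t^4\cosh^2y\;\Xi(y)$, where
$$\Xi=1+\frac{y-t}{t^3}-\lambda,\qquad\Xi'=\frac{1-t^2}{t^4}\big(t^3-3(y-t)\big).$$
Since $y=\operatorname{artanh}t>t+t^3/3$, we have $\Xi'<0$. Also $\Xi(\infty)=0$. Thus $\Xi>0$, and $\bar\rho>0$, with $\bar\rho(0)=\frac45(\frac43-\log2)$. This proves (2) of the proposition, and (4) for $p\le p_*$.

Comparing coefficients in (15) near $\tau=0$ also gives
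$$\bar\alpha(0)=-2\log2,\qquad\bar\alpha'(0)=2,\qquad\bar\gamma(0)=2-2\log2>\tfrac12\bar\rho(0).\tag{16}$$

**Step 4: extension to $p>p_*$.** Put $H=w\Gamma_u+\frac12\Gamma_u^2$. Continue $\Gamma$ by the equation
$$\varepsilon\Gamma_p=\frac{H(p,u)-H(p,m)}{u-m}+\frac{\rho(p_*)}2v^3,\tag{17}$$
which is an ODE in the space of cubics. It says exactly that $R-\rho(p_*)v^4/(2\varepsilon)$ is a function $R_0$ of $p$ alone. It holds at $p_*$ from the left, so the coefficients of $\Lambda$ are $C^1$. Hence $R(\cdot,m)$ is $C^1$, and $R_0(p_*)=R_0'(p_*)=0$.

The quadratic polynomial $g=\Gamma_u/\varepsilon^2$ solves an autonomous ODE in $\tau$. Its vector field converges in $C^\infty_{\rm loc}$ to an affine one. For $g=\bar\alpha+\bar\alpha_1u+\bar\gamma u^2$, the limit system is
$$\bar\alpha'=\bar\gamma-\bar\alpha,\qquad\bar\alpha_1'=-2\bar\alpha_1,\qquad\bar\gamma'=-3\bar\gamma+\tfrac32\bar\rho(0),$$
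and $\bar\alpha_1(0)=0$. The eigenvalues are $-1,-2,-3$. So for small parameters the solution is global and uniformly bounded, and $|g_\tau|\le C\exp(-\tau/2)$. By (17),
$$\Lambda_p=O(\varepsilon),\qquad\Lambda_{pu}=O(\varepsilon\exp(-\tau/2)),\qquad\Lambda_{pp}=O(\exp(-\tau/2)).\tag{18}$$
This completes the proof of item 4.

Finally,
$$R_0'=2p-\big(1-m^2+\varepsilon^2g(m)\big)g_\tau(m).$$
For large $\tau$ this is comparable to $p$. On bounded $\tau$-intervals it converges in $C^1$ to $2-\bar\alpha'$. By (16), $\bar\gamma'<0$, so $\bar\alpha''\le-\bar\alpha'$ and $2-\bar\alpha'\ge2(1-\exp(-\tau))$. Since $R_0'(p_*)=0$, item 3 follows. ∎

Fix a smooth function $\chi(p)$ that vanishes for $p\le\frac14$ and equals $1$ for $p\ge\frac12$. Define the cubic
$$\Theta=\Lambda-p\Lambda_p-\tfrac13\chi u\Lambda_u+\tfrac\varepsilon6\chi'u^2v .$$
Divide it by $q$:
$$\Theta=K_1(p)\,v+K_0(p)+q\,\Theta_1.$$
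The functions $K_0,K_1$ are continuous and piecewise smooth.

**Lemma 4.** *Uniformly in $p>0$ and $|u|\le2$,*
$$K_1=(\tfrac23+o(1))\hat p^3,\qquad|K_0|+p|K_0'|\le o(1)\hat p^3,\qquad|q\Theta_1|\le C\hat p^2\sqrt{\varepsilon R}.$$

*Proof.* For $p\le\frac12$ we have $\Theta=O(p^3)$. For $p\ge\frac12$,
$$\Theta=\tfrac23u+c_*+\tilde\Theta,\qquad\tilde\Theta=\Gamma-p\Gamma_p-\tfrac13u\Gamma_u.$$
So $\Theta_1=O(\delta)$ on $[\frac12,p_*]$ by (14), and $\Theta_1=O(\varepsilon)$ for $p>p_*$ by Step 4. This proves the last bound.

For $p<p_*$, let $\vartheta=\Theta(P,U)$. Then
$$K_1=\frac{\vartheta_+-\vartheta_-}D,\qquad K_0=\frac{(U_+-m)\vartheta_--(U_--m)\vartheta_+}D.$$
We estimate $K_0'$ and $K_1'$ in four regions.

- **$p\le\frac12$.** Here $\vartheta'=\varepsilon U'^2-2P^2-\frac\varepsilon6(\chi(P)U^2)''=-2P^2(1+O(\varepsilon))$, and $\vartheta$ vanishes at the endpoints. By (11), $K_1'=(2+o(1))p^2$ and $K_0'=o(1)p^2$.
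- **$\frac12\le p\le p_*-\varepsilon$.** Along the profile, $\tilde\Theta=\Sigma-2P\Phi-\frac13UG$. This is $O(\delta)$, and its $x$-derivative is $-2P^2+O(\varepsilon)$. Applying the interpolation formulas to $\tilde\Theta$ and using (10) gives $K_1'=2p^2+O(|m|+\varepsilon/\delta)$ and $K_0'=O(|m|+\varepsilon/\delta)$.
- **Bounded $\tau$.** On each side of $\tau=0$, $\tilde\Theta/\varepsilon$ converges smoothly to an odd polynomial in $u$, and $q$ converges to an even one. So $K_1'$ is bounded and $K_0'\to0$.
- **$p>p_*$.** By (18), $|K_0'|+|K_1'|\le Cp\exp(-\tau/2)$.

Together these give $p|K_0'|\le o(1)\hat p^3$. The other two bounds follow by integrating from $K_0(0)=K_1(0)=0$. ∎

## 5. The energy identity

From now on, $u$ is any smooth function on $\mathbb T$ with mean $m$ and $|u|\le2$. Put
$$b=\nabla\phi,\quad p=|b|,\quad\nu=b/p,\quad h=\operatorname{div}\nu,\quad a=(\nu\cdot\nabla)\nu,\quad V=h\nu-a,\quad\xi=\nabla u-\frac{\Lambda_u}\varepsilon\nu .$$
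On $\{p=0\}$ we set $\nu$ and its derivatives to zero. The functions of §4 are evaluated at $(p(x),u(x))$.

Let $A$ be the tangential part of $\nabla\nu$, that is, the second fundamental form of the level sets of $\phi$. Since $b$ is a gradient and $\operatorname{div}b=-v$, on $\{p>0\}$ we have
$$\nabla p=-v\nu-pV,\qquad|\nabla\nu|^2=|A|^2+|a|^2,\qquad\operatorname{div}V=h^2-|A|^2.\tag{19}$$

Define the defect measure
$$d\mathcal X=\big(R+\varepsilon|\xi|^2+p\hat p^3|\nabla\nu|^2\big)dx.$$
It is finite because $p|\nabla\nu|\le|\nabla^2\phi|$. In the integrations by parts below, the vector fields extend by zero to Lipschitz fields across $\{p=0\}$.

Expanding $\operatorname{div}(\Lambda\nu)$ with (19) gives
$$\frac\varepsilon2|\nabla u|^2+\frac{w^2}{2\varepsilon}+p^2-e=\operatorname{div}(\Lambda\nu)+R+\frac\varepsilon2|\xi|^2-(\Lambda-p\Lambda_p)h.\tag{20}$$
This also holds almost everywhere on $\{p=0\}$, because $v=0$ and $\nabla u=0$ almost everywhere there.

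We now use $\int\operatorname{div}(ZV)=0$ twice.

First take $Z=\frac\varepsilon6\chi(p)u^2$. It is supported in $\{p\ge\frac14\}$, where
$$\nabla Z=(\Lambda-p\Lambda_p-\Theta)\nu+O(\varepsilon|\xi|+\varepsilon|\nabla\nu|).$$
Together with the last bound of Lemma 4, this gives
$$\Big|\int(\Lambda-p\Lambda_p-K_1v-K_0)h\Big|\le C\sqrt\varepsilon\,\mathcal X(\mathbb T).\tag{21}$$

Next take $Z=\int_0^pK_1$. By (19),
$$-\int K_1vh=\int(pK_1-Z)h^2+pK_1|a|^2+Z|A|^2\ge c\int p\hat p^3|\nabla\nu|^2.\tag{22}$$
For the inequality, Lemma 4 gives $\min(Z,pK_1)\ge cp\hat p^3$ and $pK_1-Z\ge-o(1)p\hat p^3$, while $h^2\le d|A|^2$.

The remaining term $\int K_0h$ is linear in the curvature, whereas $\mathcal X$ is quadratic. The following estimate handles it.

**Proposition 5.** *If $K$ is continuous and piecewise $C^1$ with $|K|+p|K'|\le\hat p^3$, then*
$$\Big|\int_{\mathbb T}K(p)h\Big|\le C\mathcal X(\mathbb T).$$

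Granting this, (20)–(22) and Lemma 4 give
$$E_\varepsilon(u)-e|\mathbb T|\ge c\,\mathcal X(\mathbb T).\tag{23}$$
Proposition 5 is proved in §8, using the next two lemmas.

## 6. A director field

In a lamellar pattern, $\nu$ reverses in the middle of each layer, where $p=0$ and the weight in $\mathcal X$ degenerates. We show that the unoriented direction $N_0=\nu\otimes\nu$ is still controlled across these places.

**Lemma 6.** *There is a smooth matrix field $N$ on $\mathbb T$ with $|N|\le1$ and*
$$\int_{\mathbb T}|\nabla N|^2+\hat p^2|N-N_0|^2\le C\mathcal X(\mathbb T).$$

*Proof.* If $\mathcal X(B_1(x))\le1$, then $\int_{B_1(x)}p^2\le C$. Since $|\Delta\phi|\le3$, interior estimates bound $b$ in $C^{1/2}\cap H^1$ on $B_{1/2}(x)$. Fix $r=r(d)\le1/20$ such that the oscillation of $b$ on $B_{5r}(x)$ is then at most $1/8$. Define
$$\beta(x,s)=\min_{|n|=1}\int_{B_s(x)}\hat p^2|N_0-n\otimes n|^2=2\min_{|n|=1}\int_{B_s(x)}|\hat b\wedge n|^2 .$$

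**Step 1: compactness.** Consider a sequence of configurations with $(\varepsilon,m)\to0$, $X:=\mathcal X(B_1)\to0$ and $p(0)\le\frac14$. On $B=B_{5r}$ we have $p\le\frac12$, so $R\ge cq^2/\varepsilon$.

Where $|u|\le\frac12$, this gives $|\nabla u|\le|\xi|+C/\varepsilon\le C(\varepsilon|\xi|^2+R)$. Apply the $L^1$ Poincaré inequality to the truncation of $u$ at $\pm\frac12$. It shows that one of the sets $\{u\le-\frac12\}$ and $\{u\ge\frac12\}$ has measure at most $CX$ in $B$. The two cases are treated identically, so assume it is the first. Then
$$u=U_+(p)+f,\qquad\int_Bf^2\le CX.\tag{24}$$

Along a subsequence, $v\to1$ in $L^2(B)$, and $b\to b_\infty$ uniformly and weakly in $H^1$. The limit is a gradient with divergence $-1$, so it is analytic. By (19),
$$p^2\nabla b+v\,b\otimes b=O(p^3|\nabla\nu|).\tag{25}$$
Thus $\nabla b_\infty=-b_\infty\otimes b_\infty/|b_\infty|^2$ where $b_\infty\neq0$, and the direction of $b_\infty$ is locally constant there. By analyticity,
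$$b_\infty=-(x\cdot n-t_0)\,n\quad\text{on }B$$
for some unit vector $n$ and some $t_0$. In particular $\beta(0,5r)\to0$.

Since $b_\infty$ cannot vanish on a ball, the same argument shows by contradiction that
$$\int_{B_{r/2}(x)}\hat p^2+\mathcal X(B_1(x))\ge c\qquad\text{for all }x.\tag{26}$$

**Step 2: improvement of flatness.** We claim that for each $\theta>0$ there is $C_\theta$ such that, for $\varepsilon$ and $|m|$ small depending on $\theta$,
$$\beta(x,r)\le C_\theta\mathcal X(B_1(x))+\theta\beta(x,5r).\tag{27}$$

Suppose not. Then there is a sequence with $x=0$ and $(\varepsilon,m)\to0$ such that $\sigma^2:=\beta(0,5r)$ satisfies $\beta(0,r)>\theta\sigma^2$ and $X/\sigma^2\to0$. In particular $X\to0$.

If $p(0)>\frac14$, then $p\ge\frac18$ on $B$. The Poincaré inequality for $\nu$ then gives $\sigma^2\le CX$, which is impossible. So Step 1 applies. Rotate so that the optimal direction for $\beta(0,5r)$ is the last basis vector $e_d$. Then $b_\infty=-te_d$ with $t=x_d-t_0$.

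Let a prime denote the first $d-1$ components. The field $g=b'/\sigma$ is bounded in $L^2(B)$. By (24),
$$-\Delta g=\nabla'f/\sigma+\partial_pU_+\,\nabla'p/\sigma.$$
By (11) and (19), the last term is bounded by $C\varepsilon(|g|+p^2|\nabla\nu|/\sigma)$. Hence $\Delta g\to0$ in $H^{-1}(B)$. A subsequence converges to a harmonic field $g_\infty$, strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$.

Divide the first $d-1$ rows of (25) by $\sigma$ and pass to the limit. This gives $t^2\nabla g_\infty=t\,g_\infty\otimes e_d$. So $g_\infty/t$ is locally constant off $\{t=0\}$. By analyticity, $g_\infty=t\kappa$ for a single vector $\kappa\in\mathbb R^{d-1}$.

Testing $\beta(0,r)$ with the direction of $(-\sigma\kappa,1)$ gives
$$\beta(0,r)\le2\sigma^2\int_{B_r}|g+b_d\kappa|^2=o(\sigma^2).$$
This is a contradiction, which proves (27).

**Step 3: averaging.** Choose measurably an optimal matrix $M(x)=n\otimes n$ for $\beta(x,r)$, and let $\mathcal B=\int_{\mathbb T}\beta(x,r)\,dx$. For $|z|\le r$, apply (26) at $x+z/2$ to get
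$$|M(x+z)-M(x)|^2\le C\big(\beta(x,r)+\beta(x+z,r)+\mathcal X(B_1(x+z/2))\big).$$
Integrating and using the triangle inequality gives
$$\|M(\cdot+z)-M\|_2^2\le C(\mathcal B+\mathcal X(\mathbb T))\qquad(|z|\le6r).$$

Let $N$ be a mollification of $M$ at scale $r$. The last bound and Jensen's inequality give
$$\int|\nabla N|^2+\hat p^2|N-N_0|^2\le C(\mathcal B+\mathcal X(\mathbb T)).$$
Now test $\beta(x,5r)$ with $M(x)$, writing $N_0-M(x)=(N_0-N)+(N-M(x))$. This yields
$$\int\beta(x,5r)\,dx\le C_1(\mathcal B+\mathcal X(\mathbb T)),$$
with $C_1$ independent of $\theta$. Integrating (27) with $\theta=1/(2C_1)$ gives $\mathcal B\le C\mathcal X(\mathbb T)$. ∎

## 7. An approximate potential

On the exact profile, $K(p)\nu$ is the gradient of a bounded function. The next lemma is a quantitative version of this.

**Lemma 7.** *For $K$ as in Proposition 5, the field $F=K(p)\nu$ can be written on $\mathbb T$ as $F=\nabla Z+\mathcal E$, with $\|Z\|_\infty\le C$ and $\|\mathcal E\|_2^2\le C\mathcal X(\mathbb T)$.*

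*Proof.* Write $F=k(p)b$ with $k=K/p$. Then
$$|F|\le1,\qquad|k|\le1,\qquad|k(p)-k(\tilde p)|\le|p^2-\tilde p^2|.$$
By (19), the antisymmetric part of $\nabla F$, denoted $\operatorname{curl}F$, is $O(\hat p^3|\nabla\nu|)$. Let $\eta$ be a mollifier supported in $B_1$.

**Step 1: high frequencies.** For $|z|\le1$,
$$F(x)-F(x-z)=\nabla\int_0^1z\cdot F(x-tz)\,dt+O\Big(\int_0^1|\operatorname{curl}F|(x-tz)\,dt\Big).$$
Averaging against $\eta$ shows that $F-\eta*F$ has the required form.

**Step 2: reduction of the low frequencies.** Define $\mathcal P$ by $\mathcal P(\Phi(x))=P(x)$ for $x\in[-\ell_-,\ell_+]$, and extend it by zero to $\mathbb R$. Let $\mathcal Z(s)=\int_0^sk\circ\mathcal P$, which is uniformly bounded. Put
$$\varphi=\tfrac12\Lambda_p(p,u),\qquad\mathcal E_1=F-\nabla\mathcal Z(\varphi).$$
Then $\eta*F=\nabla(\eta*\mathcal Z(\varphi))+\eta*\mathcal E_1$, and $|\eta*\mathcal E_1|\le C$ everywhere.

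It therefore suffices to prove that, for concentric balls and $0<X\le1$,
$$\mathcal X(B_3)\le X\quad\Longrightarrow\quad\int_{B_1}|\mathcal E_1|\le C\sqrt X.\tag{28}$$
Indeed, (28) gives $|\eta*\mathcal E_1(x)|^2\le C\mathcal X(B_3(x))$ for every $x$, which we integrate over $\mathbb T$.

**Step 3: pointwise bounds.** We have
$$\mathcal E_1=\big(k(p)-k(\mathcal P(\varphi))\big)b+k(\mathcal P(\varphi))(b-\nabla\varphi).$$

The first term is at most $C\sqrt R$. For $p\ge2$ this follows from $p\le C\sqrt R$. For $p\le2$ it suffices to bound $Q(p,u)=p^2-\mathcal P^2(\varphi)$. This function vanishes at $u=U_\pm(p)$. Also $\mathcal P^2$ is Lipschitz, since $(\mathcal P^2)'(\Phi)=-2(U-m)$. There are three cases.

- If $p\le p_*-\varepsilon$, then $|Q_u|\le C\delta$ and $D\ge c$. So $|Q|\le C\delta|q|$.
- If $p_*-\varepsilon\le p\le p_*$, the coefficients of $\varphi$ are $O(\varepsilon)$, and $|(\mathcal P^2)''|\le C/\varepsilon$ on the relevant range. So $|Q_{uu}|\le C\varepsilon$ and $|Q|\le C\varepsilon|q|$.
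- If $p_*<p\le2$, then $|Q_p|\le C$ gives $|Q|\le C(\varepsilon v^2+p-p_*)$.

In each case $|Q|\le C\sqrt R$ by Proposition 3.

For the second term, (19) and the definition of $R$ give
$$2(b-\nabla\varphi)=R_p\nu+p\Lambda_{pp}V-\Lambda_{pu}\xi$$
almost everywhere, with left derivatives at $p=p_*$. By item 4 of Proposition 3, the last two terms have integral at most $C\sqrt X$ on $B_1$. It remains to bound $\int_{B_1}|R_p|$.

**Step 4: the set where $p$ is close to $p_*$.** Test (20) with a cutoff between $B_2$ and $B_3$, and use item 4 of Proposition 3. This gives
$$\int_{B_2}\varepsilon|\nabla u|^2+w^2/\varepsilon\le C.\tag{29}$$

For $\varepsilon\le t\le\frac18$, choose a smooth function $f(p)$ with $f(0)=0$ and $0\le f'\le1$. Let $f'=1$ on $|p-p_*|\le t$ and $f'=0$ on $|p-p_*|\ge2t$, so that $0\le f\le4t$. With $\Psi=u-u^3/3$,
$$\operatorname{div}(\Psi f\nu)=fw\,\nu\cdot\nabla u+\Psi fh-f'\Psi(v+ph).$$
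On the support of $f'$ we have $\Psi(v+ph)\ge\frac12-C(w^2+h^2)$, because $\Psi v$ is close to $\frac23$ when $w$ is small. Test with a cutoff between $B_1$ and $B_2$ and use (29). We get
$$|B_1\cap\{|p-p_*|\le t\}|\le C(t+\varepsilon+X).$$

Since $\delta\ge\varepsilon$ always, it follows that $|B_1\cap\{\delta\le t\}|\le Ct$ for every $t\ge\sqrt X$. A dyadic decomposition then gives
$$|B_1\cap\{\delta\le\sqrt X\}|\le C\sqrt X,\qquad\int_{B_1\cap\{\delta>\sqrt X\}}\frac\varepsilon{\delta^2}\le C.\tag{30}$$
By Cauchy–Schwarz, $J=\min(1,\sqrt{\varepsilon R}/\delta)$ therefore satisfies $\int_{B_1}J\le C\sqrt X$.

**Step 5: the bound on $R_p$.** For $p\le p_*$, item 2 of Proposition 3 gives $|q|\le|w|+C\varepsilon/\delta$ and $|q_p|\le C\varepsilon/\delta^2$. Hence
$$|R_p|\le C\Big(\frac{\delta|q||w|}\varepsilon+|q|\Big)\le C\Big(\sqrt R\,\frac{|w|}{\sqrt\varepsilon}+J\Big).$$
For $p_*<p\le p_*+\varepsilon$, item 3 gives $|R_p|\le CJ$. For $p>p_*+\varepsilon$ it gives $|R_p|\le Cp$ and $R\ge cp\delta$, so
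$$|R_p|\le C\big(\mathbf 1_{\{\delta\le\sqrt X\}}+R/\sqrt X\big).$$
By (29) and (30), $\int_{B_1}|R_p|\le C\sqrt X$. This proves (28). ∎

## 8. Conclusion

*Proof of Proposition 5.* For matrix fields $M,M'$ define, with summation over repeated indices,
$$\mathcal V(M,M')_i=M_{ik}\partial_jM'_{jk}-M_{jk}\partial_jM'_{ik}.$$
Then $\mathcal V(N_0,N_0)=V$, so $Kh=F\cdot\mathcal V(N_0,N_0)$.

Let $N$ be the field of Lemma 6. The second derivatives cancel in $\operatorname{div}\mathcal V(N,N)$, so $|\operatorname{div}\mathcal V(N,N)|\le C|\nabla N|^2$. Lemmas 6 and 7 give
$$\Big|\int F\cdot\mathcal V(N,N)\Big|\le C\|Z\|_\infty\|\nabla N\|_2^2+C\|\mathcal E\|_2\|\nabla N\|_2\le C\mathcal X(\mathbb T).$$

With $Y=N-N_0$,
$$F\cdot\big(\mathcal V(N,N)-\mathcal V(N_0,N_0)\big)=F\cdot\mathcal V(Y,N)+K\nu_k(\mathrm{Id}-N_0)_{ij}\partial_jY_{ik}.$$
The first term is at most $C\hat p|Y||\nabla N|$.

Integrate the second term by parts. Only the tangential derivative $(\mathrm{Id}-N_0)\nabla p=pa$ of $p$ appears. So its integral is bounded by
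$$C\int(|K|+p|K'|)|\nabla\nu||Y|\le C\int(\hat p^2|\nabla\nu|)(\hat p|Y|).$$
By Lemma 6, both contributions are at most $C\mathcal X(\mathbb T)$. ∎

*Proof of Theorem 1 for $\varepsilon>0$.* Inequality (23) now holds for all smooth $u$ with mean $m$ and $|u|\le2$. By §2.2 it applies to minimizers. Hence $E_\varepsilon\ge e|\mathbb T|$ on the whole admissible class.

We have
$$|\hat b(x)\wedge\hat b(y)|\le\hat p(x)\hat p(y)|N_0(x)-N_0(y)|,\qquad\|N(\cdot+z)-N\|_2\le|z|\,\|\nabla N\|_2 .$$
So Lemma 6 and (23) give (1) for smooth $u$. The general case follows by mollification.

Suppose $E_\varepsilon(u)=e|\mathbb T|$. Then $u$ is a minimizer, and $\mathcal X=0$. By (1), $\nabla\phi$ is everywhere parallel to one unit vector $n$. So $\phi$ and $u$ depend only on $x\cdot n$.

Extend $\Lambda$ oddly in $p$. Since $\xi=0$, the pair $(\phi',u)$ solves the locally Lipschitz system
$$p'=m-u,\qquad\varepsilon u'=\Lambda_u(p,u).$$
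The profile $(P,U)$ solves the same system. Since $R=0$, Proposition 3 shows that $(\phi',u)$ takes its values on the orbit of $(P,U)$. By uniqueness, $u(x)=U(x\cdot n+t)$.

Conversely, any function of this form that is defined on $\mathbb T$ has energy $e|\mathbb T|$. ∎

*Proof of Theorem 1 for $\varepsilon=0$.* Fix a small $m$. By §2.1, $e(\varepsilon,m)\to(1-m^2)^{2/3}$ as $\varepsilon\to0$.

Given $u\in BV(\mathbb T;\{\pm1\})$ of mean $m$, take a smooth Modica–Mortola recovery sequence $u_\varepsilon$ with mean $m$ and $|u_\varepsilon|\le2$. The constant in (1) does not depend on $\varepsilon$. So the lower bound and (1) pass to the limit.

If equality holds, (1) shows that $u$ depends only on $x\cdot n$ for some $n$. Then $u$ is a periodic function of one variable, and the equality case of (2) identifies it. The converse also follows from (2). ∎
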